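\documentclass{amsart}
\usepackage{geometry}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\DIV}{\nabla{\cdot}}
\newcommand{\bH}{\mathbf{H}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}

\title[The Inf-Sup Constant of the Square]{Determination of the Inf-Sup
  Constant of the Square by Direction Splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stokes Equations, Inf-Sup Constant, Direction Splitting,
  Korn's Inequality, MAC Scheme}
\subjclass[2020]{35Q30, 35P15, 65N12}

\begin{abstract}
  We prove the conjecture that the inf-sup constant of the divergence on
  the square is $(\frac12-\frac1\pi)^{\frac12}$. The proof splits the
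  pressure operator by directions and dominates each part by
  one-dimensional operators. The same constant is obtained for rectangles
  with side ratio up to $\frac54$ and for the time-discrete Stokes problem
  with any time step. It is also the best mesh-independent constant for
  the MAC scheme on the square.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:Intro}
The subject of this paper is the inf-sup, or LBB, constant of a plane
domain $\Omega$,
\begin{equation}
  \beta(\Omega):=\inf_{0\ne p\in L^2_0(\Omega)}\ \sup_{0\ne v\in\bH^1_0(\Omega)}
  \frac{\langle p,\DIV v\rangle}{\|p\|\,\|\nabla v\|}.
\label{eq:beta}
\end{equation}
Our main claim is that, when $\Omega$ is a square,
\begin{equation}
  \beta(\Omega)^2=\frac12-\frac1\pi,\qquad\text{that is,}\qquad
  \beta(\Omega)=0.42625\ldots
\label{eq:claim}
\end{equation}

We work in a rectangle $\Omega=(0,L_1){\times}(0,L_2)$ with aspect ratio
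$a:=L_2/L_1\le1$, and with the generalized Stokes problem
\begin{equation}
  \begin{cases}
    \alpha u-\Delta u+\nabla p=f, &\text{in }\Omega,\\
    \DIV u=0, &\text{in }\Omega,\\
    u=0, &\text{on }\partial\Omega.
  \end{cases}
\label{eq:Stokes}
\end{equation}
The steady problem corresponds to $\alpha=0$. An implicit time step of
length $\tau$ leads to a value of $\alpha$ proportional to $\tau^{-1}$.
The constant \eqref{eq:beta} controls the stability of the pressure in
\eqref{eq:Stokes} and the speed of the iterations that uncouple it from the
velocity. It also determines the best constants in the inequalities of
Babu\v ska--Aziz, Friedrichs and Korn.

The question goes back to Friedrichs \cite{Fri37} and to Horgan and Payne
\cite{HP83}. The value of $\beta$ is classical for disks and ellipses. For
the square, Horgan and Payne obtained $\beta^2\ge\sin^2\frac\pi8=0.1464\ldots$
and conjectured that $\beta^2=\frac27$. That conjecture is false, since a
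right angle produces essential spectrum down to
$\frac12-\frac1\pi=0.1816\ldots$; see \cite{Fri37,Cro97,CCDL15}. Costabel and
Dauge \cite{CD15} revisited the argument of \cite{HP83} and confirmed its
lower bound for rectangles. To the best of our knowledge,
\[
  \sin^2\frac\pi8\le\beta^2\le\frac12-\frac1\pi
\]
is the state of the art for the square. The conjecture that the upper bound
is the true value is discussed in \cite{CD15,CCDL15} and is supported by the
computations of Costabel, Crouzeix, Dauge and Lafranche \cite{CCDL15}. What
has to be excluded is an isolated eigenvalue below the essential spectrum.
This cannot be done by a local analysis at the corners, because such
eigenvalues do exist in elongated rectangles \cite{CO00,CCDL15}.

Our approach has a parallel in the direction splitting algorithms of Guermond and
Minev \cite{GM10} and Guermond, Minev and Salgado \cite{GMS12}. These authors
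observed that the pressure operator of a fractional step method may be
replaced by any operator that dominates it, and that in a box a dominating
operator can be assembled from one-dimensional problems. We use a similar
comparison to prove an inequality. The difference between the free-slip and
the no-slip pressure operators is a sum of two directional parts, and we
dominate each of them by an operator that acts on one line of Fourier modes
at a time. The product $(1-\partial_{xx})(1-\partial_{yy})$ used in
\cite{GMS12} is too large to give a sharp constant. Our dominating operators
are built instead from the multipliers $|\partial_x|/(|\partial_x|+|\partial_y|)$
and $|\partial_y|/(|\partial_x|+|\partial_y|)$, with a correction of the lowest
mode.

Several ingredients are known. The comparison with free-slip conditions is
used by Kobelkov and Olshanskii \cite{KO00}; see also \cite{CO00}. Coupling
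two families of Fourier series, one for each pair of walls, is the classical
superposition method for the biharmonic equation \cite{Mel03}. Our weighted
Cauchy--Schwarz inequality is a form of Schur's test \cite{Sch11}, and the
telescoping estimate in Section~\ref{sec:sums} follows Makai \cite{Mak57}.

We go beyond \eqref{eq:claim} in three respects. First, the same value is
obtained for all aspect ratios $\frac45\le a\le1$. Second, it is the sharp
constant for every $\alpha\ge0$ when the pressure is measured in the norm of
Cahouet and Chabard \cite{CC88}. Their preconditioner is known to be uniform
in $\alpha$ \cite{BP97,KO00,MSW13}, and we find its exact condition number.
Third, the lower bound holds for the MAC scheme on every uniform grid of the
square, where stability was known with an unspecified or non-sharp constant;
see, e.g., \cite{SS97}.

The rest of this section fixes the notation. The splitting and the
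dominating operators are described in Section~\ref{sec:split}, and the
resulting one-dimensional sums are estimated in Section~\ref{sec:sums}. The
main theorem and its consequences are proved in Section~\ref{sec:main}.
Section~\ref{sec:MAC} treats the MAC scheme, and Section~\ref{sec:further}
lists what remains open.

\subsection{Notation and Preliminaries}
The scalar product and the norm of $L^2$ are written
$\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $L^2_0(\Omega)$ is the
subspace of functions with zero mean. Throughout the paper
\[
  \Theta:=\frac12+\frac1\pi,\qquad\text{so that}\qquad
  1-\Theta=\frac12-\frac1\pi .
\]
The two parity classes of indices are $P_+:=\{0,2,4,\ldots\}$ and
$P_-:=\{1,3,5,\ldots\}$. A \emph{block} is a set $I{\times}J$ with
$I,J\in\{P_+,P_-\}$. We put $b_0:=2^{-\frac12}$, $b_n:=1$ for $n\ge1$, and
\[
  k_m:=\frac{m\pi}{L_1},\qquad l_n:=\frac{n\pi}{L_2},\qquad
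  \lambda_{mn}:=k_m^2+l_n^2,\qquad \mu_{mn}:=\lambda_{mn}+\alpha .
\]
The coefficients of $p\in L^2_0(\Omega)$ in the orthonormal basis
$2(L_1L_2)^{-\frac12}b_mb_n\cos(k_mx)\cos(l_ny)$ are denoted $p_{mn}$. Since
$p_{00}=0$, the pair $(0,0)$ is omitted from all sums.

\subsection{The Pressure Operators}
Let $\Delta_D$ and $\Delta_N$ be the Dirichlet and Neumann Laplacians.
Eliminating the velocity from \eqref{eq:Stokes} gives the Schur complement
$S_\alpha:=-\DIV(\alpha-\Delta_D)^{-1}\nabla$ on $L^2_0(\Omega)$, and
\begin{equation}
  \langle S_\alpha p,p\rangle=\max_{v\in\bH^1_0(\Omega)}
  \left\{2\langle p,\DIV v\rangle-\alpha\|v\|^2-\|\nabla v\|^2\right\}.
\label{eq:S}
\end{equation}
The Cahouet--Chabard operator is
$A_\alpha:=(1+\alpha(-\Delta_N)^{-1})^{-1}$, that is,
\begin{equation}
  \langle A_\alpha p,p\rangle=\sum_{m,n}\frac{\lambda_{mn}}{\mu_{mn}}\,p_{mn}^2 .
\label{eq:A}
\end{equation}
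We define
\[
  \beta_\alpha^2:=\inf_{0\ne p\in L^2_0(\Omega)}
  \frac{\langle S_\alpha p,p\rangle}{\langle A_\alpha p,p\rangle}.
\]
Since $A_0$ is the identity, $\beta_0=\beta(\Omega)$.

\subsection{The One-Dimensional Problem}
\begin{lem}
\label{lem:1d}
Let $m\ge1$, and let $g\in L^2(0,L_2)$ have coefficients $g_n$ in the
orthonormal basis $(2/L_2)^{\frac12}b_n\cos(l_ny)$. Then
\[
  \max_{v\in H^1_0(0,L_2)}\left\{2\langle g,v\rangle-(k_m^2+\alpha)\|v\|^2-\|v'\|^2\right\}
  =\sum_n\frac{g_n^2}{\mu_{mn}}-\sum_{J\in\{P_+,P_-\}}
  \frac{\big(\sum_{n\in J}b_ng_n/\mu_{mn}\big)^2}{\sum_{n\in J}b_n^2/\mu_{mn}} .
\]
\end{lem}
\begin{proof}
Identify $H^1(0,L_2)$ with the space of sequences of cosine coefficients,
normed by $(\sum_n\mu_{mn}v_n^2)^{\frac12}$. The conditions $v(0)=v(L_2)=0$
read $\sum_{n\in J}b_nv_n=0$ for $J=P_\pm$. Hence $H^1_0(0,L_2)$ is the
orthogonal complement of the two mutually orthogonal sequences
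$(b_n/\mu_{mn})_{n\in P_\pm}$. The maximum is the squared norm of the
projection of $(g_n/\mu_{mn})_n$ onto this complement.
\end{proof}

\section{Description of the Splitting}
\label{sec:split}
In this section we reduce the lower bound on $\beta_\alpha$ to a family of
scalar inequalities, one for each line of Fourier modes.

\subsection{The Two Directional Parts}
Given a block $I{\times}J$, we define for $m\in I\setminus\{0\}$ and
$n\in J\setminus\{0\}$
\begin{equation}
\begin{aligned}
  X_m&:=k_m\sum_{j\in J}\frac{b_jp_{mj}}{\mu_{mj}}, &\qquad
  G_m(\alpha)&:=\eta+\sum_{j\in J}\frac{b_j^2}{\mu_{mj}},\\
  Y_n&:=l_n\sum_{i\in I}\frac{b_ip_{in}}{\mu_{in}}, &\qquad
  G'_n(\alpha)&:=\eta+\sum_{i\in I}\frac{b_i^2}{\mu_{in}}.
\end{aligned}
\label{eq:XY}
\end{equation}
The constant $\eta$ is zero until Section~\ref{sec:MAC}, where it is
positive. The dependence on the block is left implicit.

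\begin{prop}
\label{prop:split}
For all $p\in L^2_0(\Omega)$ and $\alpha\ge0$,
\begin{equation}
  \langle(A_\alpha-S_\alpha)p,p\rangle=\sum_{\text{blocks }I\times J}
  \Bigg(\sum_{m\in I\setminus\{0\}}\frac{X_m^2}{G_m(\alpha)}
  +\sum_{n\in J\setminus\{0\}}\frac{Y_n^2}{G'_n(\alpha)}\Bigg).
\label{eq:split}
\end{equation}
In particular $S_\alpha\le A_\alpha$.
\end{prop}
\begin{proof}
The two components of $v$ are uncoupled in \eqref{eq:S}. Expand the first one
as $\sum_{m\ge1}(2/L_1)^{\frac12}\sin(k_mx)v_m(y)$ with $v_m\in H^1_0(0,L_2)$.
Finite sums of this type are dense in $H^1_0(\Omega)$, and the functional is a
sum over $m$ of the functionals of Lemma~\ref{lem:1d}, with $g_n=k_mp_{mn}$.
The first component therefore contributes
\[
  \sum_{m,n}\frac{k_m^2}{\mu_{mn}}\,p_{mn}^2
  -\sum_{\text{blocks}}\ \sum_{m\in I\setminus\{0\}}\frac{X_m^2}{G_m(\alpha)} .
\]
The second component contributes the symmetric expression. Add the two and
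use \eqref{eq:A}.
\end{proof}

\subsection{The Dominating Operators}
Fix a block and positive weights $(w_m)_{m\in I}$ and $(w'_n)_{n\in J}$. We
share each mode between the two directions in the proportions
\[
  t_{mn}:=\frac{k_mw_m}{k_mw_m+l_nw'_n},\qquad t'_{mn}:=1-t_{mn}.
\]
For $m\in I\setminus\{0\}$ we set
\begin{equation}
  h_{mn}:=\frac{k_m^2}{t_{mn}\lambda_{mn}}
  =\frac{k_m^2+k_ml_nw'_n/w_m}{\lambda_{mn}},\qquad
  \rho_m(\alpha):=\frac1{G_m(\alpha)}\sum_{n\in J}\frac{b_n^2h_{mn}}{\mu_{mn}} .
\label{eq:rho}
\end{equation}
The numbers $\rho'_n(\alpha)$, $n\in J\setminus\{0\}$, are defined by
exchanging the roles of the two directions.

\begin{prop}
\label{prop:dom}
Assume that in each block the weights can be chosen so that all the numbers
$\rho_m(\alpha)$ and $\rho'_n(\alpha)$ are smaller than $\Theta$. Then
$\langle S_\alpha p,p\rangle>(1-\Theta)\langle A_\alpha p,p\rangle$ for all
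$p\ne0$.
\end{prop}
\begin{proof}
The Cauchy--Schwarz inequality along one line of modes gives
\[
  \frac{X_m^2}{G_m(\alpha)}\le\rho_m(\alpha)\sum_{n\in J}
  t_{mn}\frac{\lambda_{mn}}{\mu_{mn}}\,p_{mn}^2,\qquad
  \frac{Y_n^2}{G'_n(\alpha)}\le\rho'_n(\alpha)\sum_{m\in I}
  t'_{mn}\frac{\lambda_{mn}}{\mu_{mn}}\,p_{mn}^2 .
\]
Insert these bounds in \eqref{eq:split}. Each term
$\lambda_{mn}p_{mn}^2/\mu_{mn}$ of \eqref{eq:A} receives the factor
$t_{mn}\rho_m(\alpha)+t'_{mn}\rho'_n(\alpha)<\Theta$, where it is understood
that $t_{0n}=t'_{m0}=0$. Hence
$\langle(A_\alpha-S_\alpha)p,p\rangle<\Theta\langle A_\alpha p,p\rangle$.
\end{proof}

\subsection{Reduction to the Steady Problem}
\begin{lem}
\label{lem:alpha}
Assume that $n\mapsto w'_n/l_n$ is nonincreasing on $J\setminus\{0\}$. If
$\rho_m(0)<\Theta$, then $\rho_m(\alpha)<\Theta$ for all $\alpha\ge0$. The
symmetric statement holds for $\rho'_n$.
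\end{lem}
\begin{proof}
We have $h_{m0}=1>\Theta$. For $n\ge1$ the sign of $h_{mn}-\Theta$ is that of
\[
  (1-\Theta)\frac{k_m^2}{l_n^2}+\frac{k_m}{w_m}\,\frac{w'_n}{l_n}-\Theta,
\]
which decreases along $J\setminus\{0\}$. Thus, once $h_{mn}-\Theta$ is
negative, it stays negative. The ratio $\lambda_{mn}/\mu_{mn}\in(0,1]$ is
nondecreasing in $n$. Let $\gamma$ be its value at the first $n\in J$ for which
$h_{mn}<\Theta$, and let $\gamma=1$ if there is no such index. Then
\[
  \frac{h_{mn}-\Theta}{\mu_{mn}}\le\gamma\,\frac{h_{mn}-\Theta}{\lambda_{mn}},
  \qquad\forall n\in J .
\]
Multiply by $b_n^2$, sum over $n$, and add $-\Theta\eta\le-\gamma\Theta\eta$.
The result is
\[
  G_m(\alpha)(\rho_m(\alpha)-\Theta)\le\gamma\,G_m(0)(\rho_m(0)-\Theta)<0. \qedhere
\]
\end{proof}

\begin{rem}
If all the weights are equal to one and the sums in \eqref{eq:rho} are
replaced by integrals, then $\rho_m(0)$ becomes
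$\frac2\pi\int_0^\infty\frac{1+u}{(1+u^2)^2}\,du=\Theta$. There is thus no room
at high frequencies, and the result depends on the sign of the quadrature
errors. This sign is unfavorable for the sums over odd indices. We correct it
by lowering the weight of the index $1$.
\end{rem}

\section{Analysis of the One-Dimensional Sums}
\label{sec:sums}
We now evaluate $\rho_m(0)$ and prove the scalar inequalities that are needed.
In this section $s>0$, $z:=s^2$ and $\xi:=\frac{\pi s}2$. We define
\[
  f_n(s):=\frac{4nz}{(z+n^2)^2},\qquad
  E_+(s):=\coth\xi-\frac{\pi\xi}{2\sinh^2\xi},\qquad
  E_-(s):=\tanh\xi+\frac{\pi\xi}{2\cosh^2\xi}.
\]

\subsection{A Scalar Criterion}
\begin{lem}
\label{lem:crit}
Let $J=P_\pm$, $m\ge1$ and $s:=k_m/l_1$. Then
\begin{equation}
  \rho_m(0)=\frac12\pm\frac{\xi}{\sinh2\xi}
  +\frac{(\tanh\xi)^{\pm1}}{\pi w_m}\sum_{n\in J}w'_nf_n(s).
\label{eq:rho0}
\end{equation}
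The right-hand side is smaller than $\Theta$ if and only if
\begin{equation}
  \sum_{n\in J}w'_nf_n(s)<w_mE_\pm(s).
\label{eq:crit}
\end{equation}
\end{lem}
\begin{proof}
The partial fraction expansions of $\coth$ and $\tanh$ give
\[
  \sum_{n\in P_\pm}\frac{b_n^2}{s^2+n^2}=\frac\pi{4s}(\coth\xi)^{\pm1}.
\]
Applying $-\frac s2\frac d{ds}$ to both sides, we obtain
\begin{equation}
  \sum_{n\in P_\pm}\frac{b_n^2s^2}{(s^2+n^2)^2}
  =\Big(\frac12\pm\frac\xi{\sinh2\xi}\Big)\frac\pi{4s}(\coth\xi)^{\pm1}.
\label{eq:self}
\end{equation}
Since $\lambda_{mn}=l_1^2(s^2+n^2)$, substitution in \eqref{eq:rho} yields
\eqref{eq:rho0}. The criterion follows from the identity
$E_\pm(s)=(\coth\xi)^{\pm1}(1\mp\pi\xi/\sinh2\xi)$.
\end{proof}

\subsection{Estimates on the Sums}
Only the weight of the index $1$ will differ from one, so the left-hand side of
\eqref{eq:crit} is one of
\[
  F_+(s):=\sum_{n=2,4,\ldots}f_n(s),\qquad
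  F_-(s,w):=wf_1(s)+\sum_{n=3,5,\ldots}f_n(s).
\]

\begin{lem}
\label{lem:sums}
Let $\omega:=0.74$. The following inequalities hold.
\begin{enumerate}
\item[(i)] $F_+(s)<E_+(s)$ for $s\ge1$.
\item[(ii)] $F_+(s)<\omega E_+(s)$ for $\frac45\le s\le\frac54$.
\item[(iii)] $F_-(s,w)<1<E_-(s)$ for $s\ge\frac45$ and $w\le\omega$.
\item[(iv)] For each $a\in[\frac45,1]$ there is $\omega_a\in[0.63,\omega]$ such that
\[
  F_-(a,\omega)<\omega_aE_-(a),\qquad F_-(1/a,\omega_a)<\omega E_-(1/a).
\]
\end{enumerate}
\end{lem}
\begin{proof}
For $n\ge2$ we have
\[
  \frac z{z+n(n-2)}-\frac z{z+n(n+2)}=\frac{4nz}{(z+n^2)^2-4n^2}>f_n(s),
\]
and telescoping gives the tail estimate
\begin{equation}
  \sum_{n=j,j+2,\ldots}f_n(s)<\frac z{z+j(j-2)},\qquad j\ge2 .
\label{eq:tail}
\end{equation}

\smallskip\noindent$\bullet$ \underline{Proof of (i):}
By \eqref{eq:tail} with $j=4$,
\[
  F_+(s)<\frac{8z}{(z+4)^2}+\frac z{z+8}=1-\frac{128}{(z+4)^2(z+8)} .
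\]
Since $\coth\xi>1$, it suffices to show that
$\frac{\pi\xi}{2\sinh^2\xi}(z+4)^2(z+8)\le128$. At $s=1$ the left-hand side is
less than $105$. For $s\ge1$ its logarithmic derivative with respect to $s$ is
\[
  \frac1s-\pi\coth\xi+\frac{4s}{s^2+4}+\frac{2s}{s^2+8}\le1-\pi+1+\frac12<0 .
\]

\smallskip\noindent$\bullet$ \underline{Proof of (ii):}
The function $E_+$ is concave. Indeed,
\[
  \frac{d^2E_+}{d\xi^2}=\frac{(1+\pi)\sinh2\xi-\pi\xi(\cosh2\xi+2)}{\sinh^4\xi},
\]
a comparison of Taylor coefficients shows that
$3\sinh2\xi\le2\xi(\cosh2\xi+2)$, and $\frac23(1+\pi)<\pi$. Next we bound $F_+$
by a convex function. For $s\ge\frac45$,
\[
  \frac{48s-8}{125}-f_2(s)
  =\frac{8(s-1)^2(6s^3+11s^2+64s-16)}{125(s^2+4)^2}\ge0,
\]
and
\[
  \sum_{n=4,6,\ldots}f_n(s)\le s^2\sum_{n=4,6,\ldots}\frac4{n^3}
  =\frac{\zeta(3)-1}2\,s^2<0.102\,s^2 .
\]
Hence $F_+(s)<\Pi(s):=0.384\,s-0.064+0.102\,s^2$. The function
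$\omega E_+-\Pi$ is concave, so it is enough to check its sign at the two
endpoints. We have $E_+(\frac45)>0.4189$ and $E_+(\frac54)>0.7872$, so that
\[
  \Pi(\tfrac45)<0.309<\omega E_+(\tfrac45),\qquad
  \Pi(\tfrac54)<0.576<\omega E_+(\tfrac54).
\]

\smallskip\noindent$\bullet$ \underline{Proof of (iii):}
The derivative
$dE_-/d\xi=(1+\frac\pi2-\pi\xi\tanh\xi)/\cosh^2\xi$ is negative for
$s\ge\frac45$, because $\xi\tanh\xi>1$ there. Thus $E_-$ decreases to its limit
$1$ on $[\frac45,\infty)$. By \eqref{eq:tail} with $j=5$,
\begin{equation}
  F_-(s,w)<wf_1(s)+r(s),\qquad r(s):=\frac{12z}{(z+9)^2}+\frac z{z+15}.
\label{eq:r}
\end{equation}
Expanding, we find
\[
  1-\omega f_1(s)-r(s)=
  \frac{0.04\,z^2(z-21)^2+341.4\,z^2-1076.4\,z+1215}{(z+1)^2(z+9)^2(z+15)} .
\]
This is positive, since $1076.4^2<4\times341.4\times1215$.

\smallskip\noindent$\bullet$ \underline{Proof of (iv):}
The function $f_1(a)=f_1(1/a)$ increases on $(0,1]$, the function $r$ increases
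on $(0,3]$, and $E_-$ decreases on $[\frac45,\infty)$. In view of \eqref{eq:r},
both inequalities hold for all $a\in[a_1,a_2]$, with a constant $\omega_a$, as
soon as $U_1<V_1$ and $U_2<V_2$, where
\begin{align*}
  U_1&:=\omega f_1(a_2)+r(a_2), & V_1&:=\omega_aE_-(a_2),\\
  U_2&:=\omega_af_1(a_2)+r(1/a_1), & V_2&:=\omega E_-(1/a_1).
\end{align*}
Three intervals suffice. In the following table the values of $U_i$ are
rounded up and those of $V_i$ are rounded down.
\[
\begin{array}{|c|c||c|c||c|c|}
\hline
[a_1,a_2] & \omega_a & U_1 & V_1 & U_2 & V_2\\ \hline
{[0.80,0.85]} & 0.63 & 0.859 & 0.868 & 0.877 & 0.884\\
{[0.85,0.90]} & 0.66 & 0.885 & 0.895 & 0.892 & 0.907\\
{[0.90,1.00]} & 0.71 & 0.923 & 0.929 & 0.928 & 0.929\\ \hline
\end{array}
\]
This completes the proof.
\end{proof}

\section{The Inf-Sup Constant of the Square}
\label{sec:main}
We can now prove \eqref{eq:claim}, which is the case $a=1$, $\alpha=0$ of the
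theorem below.

\subsection{The Sharp Bound}
\begin{thm}
\label{thm:main}
Let $\Omega$ be a rectangle with aspect ratio $\frac45\le a\le1$, and let
$\alpha\ge0$. Then, for all nonzero $p\in L^2_0(\Omega)$,
\begin{equation}
  \Big(\frac12-\frac1\pi\Big)\langle A_\alpha p,p\rangle
  <\langle S_\alpha p,p\rangle\le\langle A_\alpha p,p\rangle,
\label{eq:main}
\end{equation}
and neither constant can be improved. In particular
$\beta_\alpha^2=\frac12-\frac1\pi$, and the infimum is not attained.
\end{thm}
\begin{proof}
The upper bound is part of Proposition~\ref{prop:split}. It is attained by
taking $p_{mn}=(-1)^{(m+n)/2}\mu_{mn}$ for $m,n\in\{2,4\}$ and $p_{mn}=0$
otherwise, since all the $X_m$ and $Y_n$ then vanish.

\smallskip\noindent$\bullet$ \underline{Lower bound:}
Consider a block $I{\times}J$. Take all the weights equal to one, except for
\[
  w'_1:=\omega\quad\text{if }J=P_-,\qquad\qquad
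  w_1:=\begin{cases}\omega&\text{if }I=P_-,\ J=P_+,\\
  \omega_a&\text{if }I=J=P_-.\end{cases}
\]
These exceptional weights lie in $[\frac13,\omega]$, so the monotonicity
assumption of Lemma~\ref{lem:alpha} holds in both directions. By
Proposition~\ref{prop:dom} and Lemma~\ref{lem:alpha}, it remains to verify
\eqref{eq:crit} for each line $m\in I\setminus\{0\}$, where $s=am$, and its
symmetric counterpart for each line $n\in J\setminus\{0\}$, where $s=n/a$.

A line of index at least $2$ has weight one and $s\ge\frac85$. The criterion
then follows from Lemma~\ref{lem:sums}(i) if the sum runs over $P_+$, and from
(iii) if it runs over $P_-$. A line of index $1$ has
$s\in\{a,1/a\}\subset[\frac45,\frac54]$. If the sum runs over $P_+$, the line
has weight $\omega$ and the criterion is (ii). The two remaining lines are
$m=1$ and $n=1$ in the block $P_-{\times}P_-$, and their criteria are the two
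inequalities in (iv).

\smallskip\noindent$\bullet$ \underline{Sharpness of the lower bound:}
For $\alpha=0$ this is known \cite{Cro97,CCDL15}. The following argument covers
all $\alpha\ge0$. Let $d_i:=2\pi/L_i$. Define $p$ by
\[
  p_{mn}:=\frac{k_m+l_n}{\lambda_{mn}}\quad
  \text{if $m,n$ are even and }0<\lambda_{mn}\le R^2,
\]
and $p_{mn}:=0$ otherwise. Comparing the sum with an integral in polar
coordinates, we get, as $R\to\infty$,
\[
  \langle A_\alpha p,p\rangle=\frac{\log R}{d_1d_2}
  \int_0^{\pi/2}(\cos\phi+\sin\phi)^2\,d\phi+\mathcal O(1)
  =\frac{\pi+2}2\,\frac{\log R}{d_1d_2}+\mathcal O(1).
\]
Fix $M>0$ and set $c_M:=\int_0^M\frac{1+u}{(1+u^2)^2}\,du$. Let $m$ be even with
$0<k_m\le R/(1+M)$. The terms of $X_m$ are nonnegative, and all the even modes
with $l_n\le Mk_m$ are present. By the convergence of Riemann sums,
\[
  X_m\ge\frac{c_M+o(1)}{d_2k_m},\qquad G_m(\alpha)=\frac{\pi/2+o(1)}{d_2k_m},
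\]
where $o(1)\to0$ as $m\to\infty$, independently of $R$. It follows that
\[
  \sum_m\frac{X_m^2}{G_m(\alpha)}\ge\frac{2c_M^2}\pi\,\frac{\log R}{d_1d_2}-o(\log R),
\]
and the same bound holds in the other direction. By \eqref{eq:split},
$1-\beta_\alpha^2\ge8c_M^2/(\pi(\pi+2))$. Finally $c_M\to\frac{\pi+2}4$ as
$M\to\infty$, which gives $1-\beta_\alpha^2\ge\frac{\pi+2}{2\pi}=\Theta$.
\end{proof}

\begin{rem}[Elongated Rectangles]
\label{rem:long}
Some restriction on $a$ is necessary, as is known from \cite{CO00,CCDL15}. Take
$\alpha=0$, $p_{1n}=b_n/\lambda_{1n}$ for even $n$, and $p_{mn}=0$ otherwise.
Keeping only the term $X_1^2/G_1(0)$ in \eqref{eq:split} and using
\eqref{eq:self}, we obtain
\[
  \beta(\Omega)^2\le\frac12-\frac{\pi a}{2\sinh\pi a}.
\]
The right-hand side is smaller than $\frac12-\frac1\pi$ when $a\le0.54$.
\end{rem}

\begin{rem}[Pressure Iterations]
The condition number of $A_\alpha^{-1}S_\alpha$ is exactly
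$2\pi/(\pi-2)=5.5038\ldots$ for every $\alpha\ge0$. The preconditioned Uzawa
update $p\mapsto p-\chi A_\alpha^{-1}\DIV u$ multiplies the error by
$1-\chi A_\alpha^{-1}S_\alpha$. For $\chi=1$ this is the pressure update of the
rotational projection method, and its contraction factor in the norm induced by
$A_\alpha$ is $\frac12+\frac1\pi$. The best choice is $\chi=4\pi/(3\pi-2)$, with
factor $(\pi+2)/(3\pi-2)$.
\end{rem}

\subsection{The Constants of Babu\v ska--Aziz, Friedrichs and Korn}
Let $C$ be the smallest constant such that every $p\in L^2_0(\Omega)$ is the
divergence of some $v\in\bH^1_0(\Omega)$ with $\|\nabla v\|^2\le C\|p\|^2$. Let
$\Gamma$ be the smallest constant such that
$\|\operatorname{Re}g\|^2\le\Gamma\|\operatorname{Im}g\|^2$ for all holomorphic
$g\in L^2(\Omega)$ with zero mean. Let $K$ be the smallest constant such that
$\|\nabla u\|^2\le K\|\sym\nabla u\|^2$ for all $u\in\bH^1(\Omega)$ with
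$\int_\Omega(\partial_xu_2-\partial_yu_1)=0$.

\begin{cor}
For the square, and for all rectangles with $\frac45\le a\le1$,
\[
  C=\frac{2\pi}{\pi-2},\qquad \Gamma=\frac{\pi+2}{\pi-2},\qquad K=\frac{4\pi}{\pi-2}.
\]
\end{cor}
\begin{proof}
The solution of $\DIV v=p$ of least norm satisfies
$\|\nabla v\|^2=\langle S_0^{-1}p,p\rangle$, so $C=\beta^{-2}$. Costabel and
Dauge \cite{CD15} proved that $C=\Gamma+1$ in every bounded plane domain for
which one of the two constants is finite.

The identity $K=2C$ is due to Horgan and Payne \cite{HP83} for smooth simply
connected domains, and we check it for a rectangle. Write
$\nabla u=e+q\mathsf J$, where $e$ is symmetric, $q\in L^2_0(\Omega)$ and
$\mathsf J=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. For
$v\in\bH^1_0(\Omega)$ let $\mathsf Rv$ be the matrix with rows
$(\partial_yv_i,-\partial_xv_i)$. A square-integrable matrix field is a gradient
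if and only if it is orthogonal to all the fields $\mathsf Rv$. For a given $q$,
the possible strains $e$ are therefore the symmetric fields such that
\[
  \langle e,\sym\mathsf Rv\rangle=-\langle q,\DIV v\rangle,\qquad
  \forall v\in\bH^1_0(\Omega).
\]
The skew part of $\mathsf Rv$ is $\frac12(\DIV v)\mathsf J$, and
$\|\DIV v\|\le\|\nabla v\|$. Hence
\[
  \min\|e\|^2=\sup_{v\ne0}
  \frac{\langle q,\DIV v\rangle^2}{\|\nabla v\|^2-\frac12\|\DIV v\|^2}
  =\langle S_0(1-\tfrac12S_0)^{-1}q,q\rangle .
\]
The supremum of $\|q\|^2/\|e\|^2$ is thus $\beta^{-2}-\frac12$. Since
$\|\nabla u\|^2=\|e\|^2+2\|q\|^2$, we conclude that $K=2\beta^{-2}$.
\end{proof}

\section{Analysis of the MAC Scheme}
\label{sec:MAC}
We show in this section that the constant of Theorem~\ref{thm:main} survives
discretization on a staggered grid. Let $\Omega=(0,1)^2$ be divided into
$N{\times}N$ equal cells, $N\ge2$. In the MAC scheme \cite{HW65} the pressure is
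located at the cell centers, and each velocity component is located at the
midpoints of the edges normal to it. The normal velocity vanishes on the walls,
and the tangential velocity is extended across them by odd reflection. The
discrete scalar product is $N^{-2}$ times the Euclidean one. Let $S_{\alpha,N}$
and $A_{\alpha,N}$ be the operators obtained from $S_\alpha$ and $A_\alpha$ by
using centered differences and five-point Laplacians, and let
$\beta_{\alpha,N}^2$ be the smallest eigenvalue of
$A_{\alpha,N}^{-1}S_{\alpha,N}$ on pressures with zero mean.

\begin{thm}
\label{thm:MAC}
For all $N\ge2$ and $\alpha\ge0$ we have $S_{\alpha,N}\le A_{\alpha,N}$ and
\[
  \beta_{\alpha,N}^2>\frac12-\frac1\pi,\qquad\qquad
  \lim_{N\to\infty}\beta_{\alpha,N}^2=\frac12-\frac1\pi .
\]
\end{thm}
\begin{proof}
All the indices now run over $\{0,\ldots,N-1\}$. We set
$\varphi_n:=\frac{n\pi}{2N}$ and redefine
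\[
  k_n=l_n:=2N\sin\varphi_n,\qquad b_0:=2^{-\frac12},\qquad
  b_n:=\cos\varphi_n\ \ (n\ge1),\qquad \eta:=\frac1{8N}.
\]

\smallskip\noindent$\bullet$ \underline{Splitting:}
The functions $1$ and $\sqrt2\cos(n\pi y)$, sampled at $y_j=(j-\frac12)/N$, form
an orthonormal basis of eigenvectors of the one-dimensional Neumann matrix, with
eigenvalues $l_n^2$. The $n$-th vector takes the values $\sqrt2b_n$ at $y_1$ and
$(-1)^n\sqrt2b_n$ at $y_N$. The odd reflection adds to the Neumann quadratic
form the term
\[
  2N\big(v(y_1)^2+v(y_N)^2\big)
  =\frac1\eta\sum_{J\in\{P_+,P_-\}}\Big(\sum_{n\in J}b_nv_n\Big)^2 .
\]
By the Sherman--Morrison formula, Lemma~\ref{lem:1d} holds with $\eta$ added to
the two denominators. In the normal direction, the centered difference maps
$\sin(m\pi x)$ to $k_m\cos(m\pi x)$. Consequently \eqref{eq:A} and all the
results of Section~\ref{sec:split} hold for the discrete operators.

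In both directions we give the weight $\omega$ to the index $1$ and the weight
one to the other indices. The index $3$ occurs only if $N\ge4$, and then
$l_3/l_1=3-4\sin^2\varphi_1>1/\omega$. Thus Lemma~\ref{lem:alpha} applies, and
by symmetry it suffices to prove that $\rho_m(0)<\Theta$ for $m\ge1$ and
$J=P_\pm$.

\smallskip\noindent$\bullet$ \underline{Evaluation of $G_m(0)$:}
Define $\kappa\in(0,1)$ by $k_m=2N\sinh\kappa$, and put $\xi:=N\kappa$ and
$s:=2\xi/\pi$. For $0\le j\le N+1$ let $g_j:=\cosh((N+1-2j)\kappa)$ if $J=P_+$,
and $g_j:=\sinh((N+1-2j)\kappa)$ if $J=P_-$. Applying the Neumann matrix plus
$k_m^2$ to $(g_1,\ldots,g_N)$ gives $N^2(g_0-g_1)(1,0,\ldots,0,\pm1)$. Solving
this system in the cosine basis and evaluating at $y_1$, we find
$g_1=4N(g_0-g_1)\sum_{n\in J}b_n^2/\lambda_{mn}$. Hence
\begin{equation}
  G_m(0)=\frac1{8N}\,\frac{g_0+g_1}{g_0-g_1}
  =\frac{\coth\kappa\,(\coth N\kappa)^{\pm1}}{8N}.
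\label{eq:Gh}
\end{equation}

\smallskip\noindent$\bullet$ \underline{Comparison with the continuous sums:}
Identity \eqref{eq:Gh} holds for all real $k_m>0$. We apply to it
$-\frac12k_m\frac d{dk_m}=-\frac12\tanh\kappa\frac d{d\kappa}$ and obtain
\begin{equation}
  \frac1{G_m(0)}\sum_{n\in J}\frac{b_n^2k_m^2}{\lambda_{mn}^2}
  =\frac1{2\cosh^2\kappa}\pm\frac{N\tanh\kappa}{\sinh2\xi}
  \le\frac12\pm\frac\xi{\sinh2\xi}.
\label{eq:selfh}
\end{equation}
The inequality is clear for the upper sign. For the lower sign it follows from
\[
  \frac{N(\kappa-\tanh\kappa)}{\sinh2\xi}\le\frac{\kappa-\tanh\kappa}{2\kappa}
  =\frac1{2\kappa}\int_0^\kappa\tanh^2u\,du\le\frac12\tanh^2\kappa .
\]

For $0<\varphi<\frac\pi2$ let $\nu:=\sin\varphi/\varphi\le1$. We have
$\cos\varphi\le\nu^3$, since the derivative of
$\sin\varphi\,(\cos\varphi)^{-\frac13}$ is
$\frac23(\cos\varphi)^{\frac23}+\frac13(\cos\varphi)^{-\frac43}\ge1$. Using also
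$\sinh\kappa\ge\nu\kappa$, we infer that
\[
  \frac{\sin\varphi\cos^2\varphi}{(\sinh^2\kappa+\sin^2\varphi)^2}
  \le\frac\varphi{(\kappa^2+\varphi^2)^2}.
\]
Since $\kappa=s\varphi_1$ and $\varphi_n=n\varphi_1$, this and \eqref{eq:Gh} give
\begin{equation}
  \frac1{G_m(0)}\sum_{n\in J}\frac{b_n^2k_ml_nw'_n}{\lambda_{mn}^2}
  \le\frac{\sinh\kappa\tanh\kappa}{\kappa^2}\,
  \frac{(\tanh\xi)^{\pm1}}\pi\sum_{n\in J}w'_nf_n(s).
\label{eq:crossh}
\end{equation}
The first factor on the right is at most one. Indeed, the function
$(\sinh^2\kappa-\kappa^2)/\kappa^4$ is increasing and is less than $\frac12$ at
$\kappa=1$, so that
$\sinh^2\kappa\le\kappa^2(1+\frac12\kappa^2)\le\kappa^2\cosh\kappa$. By
\eqref{eq:selfh} and \eqref{eq:crossh}, $\rho_m(0)$ is bounded by the right-hand
side of \eqref{eq:rho0}, and it suffices to verify \eqref{eq:crit}.

\smallskip\noindent$\bullet$ \underline{Conclusion:}
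We have $s=m\psi(\varphi_m)$ with $\psi(\varphi):=\arsinh(\sin\varphi)/\varphi$.
The numerator is concave on $[0,\frac\pi2]$ and vanishes at zero, so $\psi$
decreases from $\psi(0^+)=1$. Moreover $\psi(\frac\pi4)>0.83$ and
$\psi(\frac\pi2)>0.56$. If $m\ge2$, then $s>1$, and \eqref{eq:crit} follows from
Lemma~\ref{lem:sums}(i) or (iii). If $m=1$, then $s\in[\frac45,1]$, and
\eqref{eq:crit} follows from (ii) or from the first inequality in (iv), since
$\omega_s\le\omega$. Proposition~\ref{prop:dom} now gives the lower bound.

To identify the limit, fix a family $(p_{mn})$ with finitely many nonzero terms
and let $N\to\infty$. Then $k_m\to m\pi$, $b_n\to1$ for $n\ge1$, and $\eta\to0$.
The sums $G_m(\alpha)$ and $G'_n(\alpha)$ tend to their continuous counterparts
by dominated convergence, because $l_n\ge2n$. The discrete Rayleigh quotient
therefore tends to the continuous one. Such families are dense, so
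$\limsup_{N\to\infty}\beta_{\alpha,N}^2\le\beta_\alpha^2$, and
Theorem~\ref{thm:main} concludes the proof.
\end{proof}

\section{Further Developments}
\label{sec:further}
Theorem~\ref{thm:main} and Remark~\ref{rem:long} do not decide whether
$\beta(\Omega)^2=\frac12-\frac1\pi$ for $0.54<a<0.8$. We modified only one
weight in each direction. Proposition~\ref{prop:dom} accepts arbitrary weights,
and it could be used to locate more closely the aspect ratio at which an
isolated eigenvalue appears.

We make no claim about the cube. There each velocity component is tangent to two
pairs of walls, so the correction to the free-slip problem is no longer of rank
one on each line of modes. The vertices also contribute to the essential
spectrum, and the value of the inf-sup constant remains an open question.

\end{document}
```

The bibliography at the end of the listing is cut short. Replace the whole `thebibliography` environment with the following:

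```latex
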